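\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{assumption}{Assumption $\mathfrak A(s,\gamma)$}
\newtheorem*{remarks}{Remarks}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pen}{pen}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Unconditional limits of semidefinite programming\\ for joint variable and rank selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a regression with $n$ responses, a coefficient matrix of rank $r$ with $s$ nonzero rows can be estimated at the rate $rn+sr$, up to logarithms, by a combinatorial search. We show that no convex penalty defined by a semidefinite program of polynomial size does as well. For well-conditioned designs with at least $s^2$ predictors, the best rate among all such penalties is $rn+s\sqrt{rn}$, up to logarithms, and we give a penalty that attains it. The lower bound uses no unproved hardness assumption. It follows from a general theorem: on Gaussian or Rademacher data, the value of any semidefinite program of size $R$ with a fixed feasible set is majorized by a polynomial of degree $O(\log^4R)$ with nearly the same mean. Lower bounds for low-degree polynomials therefore transfer to all such programs, including the sum-of-squares hierarchy. As applications, we show that semidefinite relaxations cannot certify sparse eigenvalues of Gaussian designs much beyond the square root of the sample size, and that they need size $\exp(cn^{1/4})$ to beat the trivial approximation for Max-3XOR on $n$ variables.
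\end{abstract}

\section{Introduction}\label{sec:intro}

Consider $m$ observations on $n$ responses and $p$ predictors, related by
\begin{equation}\label{model}
Y=XA+E.
\end{equation}
The $m\times p$ design $X$ is fixed, and the entries of $E$ are independent $N(0,\sigma^2)$. We suppose that $A$ lies in the cone $\cM(s,r)$ of $p\times n$ matrices with at most $s$ nonzero rows and rank at most $r$, where $1\le r\le s\wedge n$ and $s\le p$. Once its support is known, such a matrix is described by about $r(n+s)$ numbers. \citet{BSW} showed that both restrictions can be exploited at once: their joint rank and row selection (JRRS) estimator has prediction risk of order $\sigma^2r\{n+s\log(ep/s)\}$.

This estimator searches over all sets of predictors. The two faster procedures analyzed in the same paper require the global minimum of a nonconvex criterion, while the accompanying algorithm is in general guaranteed only to approach stationary points. By contrast, either restriction alone has a convex treatment, the group Lasso for rows and the nuclear norm for rank, and both are small semidefinite programs. It is natural to look for a tractable convex penalty that plays the same role in the joint model. We prove that no small semidefinite program provides one, and we find the best rate that such programs can reach.

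We say that a convex set has \emph{size} at most $R$ if it is an affine image of a set
\[
\{Q\in\RR^{R\times R}: Q\succeq0,\ Q\in\mathcal L\},\qquad \mathcal L\text{ an affine subspace}.
\]
The size of a convex function is the size of its epigraph. This quantity is also called semidefinite extension complexity. Auxiliary variables and arbitrary real coefficients are allowed. The $\ell_1$, group, nuclear and max norms have polynomial size. So do their sums and infimal convolutions, and the norms produced by any fixed level of the sum-of-squares hierarchy.

The article proceeds as follows. In Section~\ref{sec:upper} we construct two norm penalties. By Theorem~\ref{thm:upper}, the first attains the JRRS rate up to the form of the logarithm, so convexity itself is no obstacle. The second has polynomial size and attains $rn+s\sqrt{rn}\log(ep)$. Theorem~\ref{thm:lower} in Section~\ref{sec:lower} shows that \emph{every} convex penalty of size $R$ has maximal risk at least of order
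\[
\sigma^2\Bigl\{rn+\frac{s\sqrt{rn}}{\log^6(R+pn)}\Bigr\}.
\]
Section~\ref{sec:comp} contains the reason, and our main result. Theorem~\ref{thm:main} states that whatever a semidefinite program of size $R$ certifies about random data in its objective is also certified, almost as well, by one scalar polynomial of degree $O(\log^4R)$. This principle is not specific to regression, and Section~\ref{sec:apps} applies it to two other problems. All proofs are in the Appendix.

\subsection{Background}\label{sec:background}

Up to logarithms, the group Lasso has rate $sn$ in model (\ref{model}) \citep{LPVT}, and nuclear norm penalization has rate $r(n+p)$ \citep{NW}. \citet{MMS} give minimax lower bounds for the joint model and study a fast multistage procedure. \citet{OJFEH} showed that combining the norms suited to individual structures is, in order, no better than using the best one of them. \citet{ROV} designed a norm for the joint structure, but it is hard to compute. \citet{CJ} proposed measuring the statistical cost of a convex relaxation by its Gaussian complexity, and \citet{ZWJ} proved lower bounds for coordinate-separable penalties. None of these results rules out a better semidefinite program. Table~\ref{tab} places our rate among the known ones. Its second term is the geometric mean of $sr$ and $sn$.

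\begin{table}[t]
\centering
\caption{Prediction rates over $\cM(s,r)$ for a well-conditioned design with $p\ge s^2$ and $\sigma=1$. Logarithmic factors are omitted.}\label{tab}
\medskip
\begin{tabular}{rl}
\hline
Group Lasso: & $sn$\\
Nuclear norm: & $rn+pr$\\
JRRS, or a convex penalty of unrestricted size: & $rn+sr$\\
Best convex penalty of polynomial size: & $rn+s\sqrt{rn}$\\
\hline
\end{tabular}
\end{table}

Evidence of computational barriers in sparse low rank problems has been of two kinds. The first assumes that planted cliques are hard to detect \citep{BR,WBS,GMZ}. The second is unconditional and concerns a particular class of procedures. For polynomials of low degree, lower bounds usually come from a short second moment calculation \citep{KWB}. For the sum-of-squares hierarchy, they have required a separate and often long positivity argument for each problem \citep{MW,BHKKMP}. \citet{HKPRSS} connected these two classes. By averaging dual certificates over resampled data, they showed that, in robust problems, sum of squares is no stronger than the eigenvalues of low-degree \emph{matrix} polynomials. They conjectured that \emph{scalar} polynomials suffice. Our proof begins with their averaging idea. Theorem~\ref{thm:main} supplies the step to scalar polynomials when the data enter only through the objective.

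Lower bounds for all programs of a given size go back to \citet{Y}. \citet{LRS} proved the first superpolynomial bounds for general semidefinite relaxations of explicit problems. Their bounds concern worst-case instances, and for approximate constraint satisfaction they are of order $n^{c\log n/\log\log n}$. For linear programs, bounds of order $\exp(n^c)$ are known both in the worst case \citep{KMR} and for random instances \citep{BCR}. A risk bound requires a statement about typical Gaussian noise. We know of no earlier result of that type that covers all semidefinite programs of polynomial size.

\section{Convex penalties for row and rank sparsity: Estimation procedures and risk bounds}\label{sec:est}

We study the estimators
\begin{equation}\label{pls}
\hat A\in\argmin_B\bigl\{\tfrac12\|Y-XB\|_F^2+\pen(B)\bigr\}
\end{equation}
with a convex penalty. The Frobenius, operator and nuclear norms are $\|\cdot\|_F$, $\|\cdot\|_\op$ and $\|\cdot\|_*$, and $\|B\|_{2,1}$ is the sum of the Euclidean norms of the rows of $B$. The matrix $B_J$ agrees with $B$ on the rows in $J$ and vanishes elsewhere. The symbols $\lesssim$ and $\gtrsim$ hide numerical constants, and $c,C$ denote positive numerical constants unless stated otherwise.

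\subsection{Two joint penalties}\label{sec:upper}

Let the columns of $X$ have unit length, let $\phi$ be the largest eigenvalue of $X'X$, and put $\ell=\log(ep)$. Define
\begin{align*}
\Omega_0(B)&=\max\bigl\{\langle H,B\rangle:\ \|H_I\|_\op^2\le C_0\phi(n+s\ell)\text{ whenever }|I|\le s\bigr\},\\
\Omega_1(B)&=\frac12\min\Bigl\{\phi n\tr W+C_0\ell\sqrt n\sum_{j,k}|W_{jk}|+\tr V:\ \begin{pmatrix}W&B\\B'&V\end{pmatrix}\succeq0\Bigr\}.
\end{align*}
Up to scale, $\Omega_0$ is one of the norms of \citet{ROV}. The norm $\Omega_1$ applies the sparse PCA relaxation of \citet{dAEJL} to the left factor of $B$, as in \citet{BMP}. We combine each with the two classical penalties. Set
\[
\psi_0=\phi r(n+s\ell),\qquad \psi_1=\phi r(n+s)+\ell s\sqrt{rn},
\]
and, for $i=0,1$,
\begin{equation}\label{pen}
\pen_i(B)=\sigma\bigl\{\Omega_i(B)+C_0\sqrt{\phi(n+s)}\,\|B\|_*+C_1\sqrt{\psi_i/s}\,\|B\|_{2,1}\bigr\}.
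\end{equation}
The size of $\pen_1$ is $O(p^2+pn)$. We use a restricted eigenvalue condition in the style of \citet{BRT}.

\begin{assumption}
We have $\|XM\|_F^2\ge\gamma\|M_J\|_F^2$ for every set $J$ of $s$ rows and every $p\times n$ matrix $M$ with $\|M_{J^c}\|_{2,1}\le4\sqrt s\,\|M_J\|_F$.
\end{assumption}

\begin{theorem}\label{thm:upper}
There are numerical constants $C_0,C_1$ such that, under $\mathfrak A(s,\gamma)$ with $\gamma>0$, the estimator (\ref{pls}) with penalty $\pen_i$ satisfies
\[
\sup_{A\in\cM(s,r)}\EE\|X\hat A-XA\|_F^2\lesssim\sigma^2\psi_i/\gamma,\qquad i=0,1.
\]
\end{theorem}

\begin{remarks}
(1) Nothing is assumed about the singular values of $A$ or the magnitudes of its rows. The design enters through at most the factor $\phi/\gamma$, as in Theorem 3 of \citet{BSW}.

(2) The weights in (\ref{pen}) depend on $s$ and $r$. The lower bound below grants the same knowledge to every competing penalty.
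\end{remarks}

\subsection{A lower bound for all penalties of a given size}\label{sec:lower}

Now let $\pen$ be any closed proper convex function, possibly taking the value $+\infty$. It may depend on $X$, $\sigma$, $s$ and $r$, but not on $Y$. So that (\ref{pls}) has a solution, we assume that $X$ has rank $p$ or that $\pen$ has bounded sublevel sets.

\begin{theorem}\label{thm:lower}
Suppose that some $s^2$ columns of $X$ have a Gram matrix with condition number at most $\kappa$. If $\pen$ has size at most $R$, then
\begin{equation}\label{lower}
\sup_{A\in\cM(s,r)}\EE\|X\hat A-XA\|_F^2\gtrsim\frac{\sigma^2}{\kappa}\Bigl\{rn+\frac{s\sqrt{rn}}{\log^6(R+pn)}\Bigr\}.
\end{equation}
If $\pen$ is a norm and $\hat A_\lambda$ is the estimator with penalty $\lambda\pen$, the same bound holds for $\sup_{A\in\cM(s,r)}\EE\inf_{\lambda>0}\|X\hat A_\lambda-XA\|_F^2$.
\end{theorem}

\begin{remarks}
(1) Let $p\ge s^2$ and let $X'X$ have bounded condition number; an orthonormal design is an example. Since $r\le\sqrt{rn}$, Theorems~\ref{thm:upper} and~\ref{thm:lower} show that $\pen_1$ is optimal, up to logarithms, among all convex penalties of polynomial size.

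(2) For $r=1$, $s=n$ and $p=n^2$, the JRRS rate is $n\log n$ and the group Lasso rate is $n^2$. The best penalties of polynomial size reach $n^{3/2}$, up to logarithms. Any penalty that reaches $n\log n$ has size at least $\exp(n^{1/12-o(1)})$.

(3) By the last assertion, no choice of the tuning parameter of a norm can help, even a choice that uses $A$.

(4) The theorem concerns estimators of the form (\ref{pls}). It makes no claim about nonconvex or multistage algorithms, and we do not determine the best rate when $p<s^2$.
\end{remarks}

\section{Computational issues: Semidefinite programs and polynomials of low degree}\label{sec:comp}

Let $\mu$ be either the standard Gaussian law on $\RR^N$ or the uniform law on $\{-1,1\}^N$. Write $f=\sum_jf_j$ for the Hermite or Walsh expansion of $f\in L^2(\mu)$ by degree. The noise operator is
\[
T_tf=\sum_je^{-tj}f_j .
\]
For $t\ge0$ it is a Markov operator that preserves $\mu$: the value $T_tf(g)$ is the average of $f$ over a noisy copy of $g$. It acts entrywise on vectors and matrices. We write $\|F\|_a$ for the $L^a(\mu)$ norm of $g\mapsto\|F(g)\|_F$.

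\subsection{A polynomial majorant for the value of a semidefinite program}

Let $K$ be a nonempty compact convex set, and let $\varphi$ be a polynomial map of \emph{pure degree} $k\ge1$, meaning that $\varphi=\varphi_k$. Our examples are $\varphi(g)=g$ and a centered sample covariance matrix. Put
\[
h(g)=\max_{x\in K}\langle\varphi(g),x\rangle,\qquad \bar h=\Bigl\|\max_{x\in K}|\langle\varphi,x\rangle|\Bigr\|_8 .
\]

\begin{theorem}\label{thm:main}
Let $K$ have size at most $R$, and let $\delta,\varepsilon\in(0,1]$. There is a real polynomial $q$ of degree at most
\begin{equation}\label{degree}
D=2k+\bigl\lceil C\delta^{-3}\log^4\{2R/(\varepsilon\delta)\}\bigr\rceil
\end{equation}
such that $\|q-T_\delta h\|_2\le\varepsilon\bar h$ and
\[
q(g)\ge e^{-k\delta}h(g)\qquad\text{for every $g$ in the support of $\mu$}.
\]
\end{theorem}

The degree does not depend on $N$. The last inequality holds even at points that are extremely atypical for $\mu$, such as data that contain a planted signal, while $\EE_\mu q\le\EE_\mu h+\varepsilon\bar h$. When $h$ is the largest eigenvalue of a random matrix, the trace of a high power gives a majorant of this kind. Theorem~\ref{thm:main} extends the trace method to all semidefinite programs.

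The difficulty is that a dual certificate, viewed as a positive semidefinite matrix function of the data, may be discontinuous and badly conditioned. Noise brings it close to a polynomial, but that polynomial need not remain positive semidefinite at atypical points. The next result shows that positivity can be kept everywhere.

\begin{theorem}\label{thm:positive}
Let $P$ be a measurable function with positive semidefinite matrix values and $\|\tr P\|_8<\infty$, and let $\delta,\eta\in(0,1]$. There is a matrix polynomial $S$ of degree at most $C\delta^{-3}\log^4\{2/(\eta\delta)\}$ such that
\[
S(g)\succeq0\ \text{ on the support of $\mu$}\qquad\text{and}\qquad\|T_\delta P-S\|_4\le\eta\|\tr P\|_8 .
\]
\end{theorem}

The proof applies the noise in many short steps. Each step splits the current function into the square of a smooth function and a conditional variance, and the variances shrink geometrically. This is why the degree grows only polylogarithmically in $1/\eta$.

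\subsection{Transfer of low-degree lower bounds}

For a probability law $\nu$ on the support of $\mu$ with finite moments, let
\[
\Lambda_D(\nu)=\sup\{\EE_\nu q:\ \deg q\le D,\ \|q\|_2\le1\}.
\]
This is the norm of the low-degree likelihood ratio \citep{KWB}. We write $w(K)=\EE\max_{x\in K}\langle G,x\rangle$ for the Gaussian width of $K$, where $G$ is standard Gaussian.

\begin{corollary}\label{cor:transfer}
In the setting of Theorem~\ref{thm:main}, every such $\nu$ satisfies
\begin{equation}\label{transfer}
e^{-k\delta}\,\EE_\nu h\le\EE_\mu h+\{\Lambda_D(\nu)^2-1\}^{1/2}\sd_\mu(h)+\varepsilon\Lambda_D(\nu)\bar h .
\end{equation}
In particular, if $\mu$ is Gaussian, $\varphi(g)=g$ and $0\in K$, then
\begin{equation}\label{transfer2}
\EE_\nu h\lesssim\Lambda_D(\nu)\,w(K)\qquad\text{with } D=\lceil C\log^4(2R)\rceil .
\end{equation}
\end{corollary}

\begin{remarks}
(1) Suppose that a solution with a large objective value can be planted so that polynomials of degree $D$ do not notice it. Then every relaxation of size $\exp(cD^{1/4})$ has a large value on pure noise. Level $j$ of the sum-of-squares hierarchy in $N$ variables has size $N^{O(j)}$, so this covers all levels up to $cD^{1/4}/\log N$.

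(2) The set $K$ may not depend on the data, so we do not obtain the conjecture of \citet{HKPRSS} for programs with data-dependent constraints. We have not tried to optimize the exponents in (\ref{degree}).
\end{remarks}

\section{Applications}\label{sec:apps}

We apply Corollary~\ref{cor:transfer} to one question in statistics and one in combinatorial optimization.

\subsection*{Verifying conditions on the design}

Guarantees such as Theorem~\ref{thm:upper} rest on sparse eigenvalues, which one would like to check for a given design. Let $X$ be an $m\times p$ matrix of independent $N(0,1)$ variables and $\hat\Sigma=X'X/m$. Let $K$ be a compact convex set of positive semidefinite matrices of trace one that contains $uu'$ for every $s$-sparse unit vector $u$. Then
\[
\gamma_K=\min_{M\in K}\tr(\hat\Sigma M)
\]
is a certified lower bound on the smallest $s$-sparse eigenvalue of $\hat\Sigma$. That eigenvalue tends to one when $s\log p=o(m)$. Mutual coherence certifies this only when $s\ll\sqrt{m/\log p}$, and no relaxation of polynomial size goes much further.

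\begin{corollary}\label{cor:re}
For each $\delta\in(0,1)$ there is a constant $C_\delta$ with the following property. If $K$ has size at most $R$ and $C_\delta\sqrt m\log^6(2Rp)\le s\le\sqrt p$, then $\EE\gamma_K\le\delta+5/\sqrt m$.
\end{corollary}

For the restricted isometry property, this square-root barrier was known under a planted dense subgraph assumption \citep{WBP} and for low-degree polynomials \citep{DKWB}. Like the latter authors, we plant a negative spike.

\subsection*{Random constraint satisfaction}

Given $N$ triples $e\subset\{1,\dots,n\}$ and signs $g_e$, Max-3XOR asks for $a\in\{-1,1\}^n$ that satisfies as many of the equations $\prod_{i\in e}a_i=g_e$ as possible. With $x(a)=(\prod_{i\in e}a_i)_e$, the fraction satisfied is $1/2+\langle g,x(a)\rangle/(2N)$.

\begin{corollary}\label{cor:xor}
For each $\delta\in(0,1)$ there is $c_\delta>0$ such that, for all large $n$, some family of $N=\lceil2n/\delta^2\rceil$ triples has the following properties. For uniform random signs, $\EE\max_a\langle g,x(a)\rangle\le\delta N$. Yet every compact convex set $K\subset[-1,1]^N$ of size at most $\exp(c_\delta n^{1/4})$ that contains all the $x(a)$ satisfies
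\[
\EE\max_{x\in K}\langle g,x\rangle\ge(1-\delta)N .
\]
\end{corollary}

Thus semidefinite relaxations of this size cannot improve on the approximation ratio $1/2$ of a random assignment by any fixed amount. This replaces the quasi-polynomial bound that follows from \citet{LRS} by a stretched exponential one, and it holds on average over the signs.

\appendix
\section*{Appendix}
\setcounter{section}{1}

We take $\sigma=1$ throughout, by rescaling. The proof of Theorem~\ref{thm:lower} uses Corollary~\ref{cor:transfer}, which depends only on Theorems~\ref{thm:main} and~\ref{thm:positive}.

\subsection{Proof of Theorem \ref{thm:upper}}

Drop the index $i$. We have $\Omega(B)=\max_{H\in\cC}\langle H,B\rangle$ for a compact convex set $\cC$. For $i=0$ this is the definition. For $i=1$, semidefinite duality gives
\[
\cC=\bigl\{H:\ HH'\preceq\phi nI+Z\text{ for some symmetric }Z\text{ with }\max_{j,k}|Z_{jk}|\le C_0\ell\sqrt n\bigr\}.
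\]
Fix $A\in\cM(s,r)$. Choose a set $J$ of $s$ rows and an orthogonal projection $\Pi$ of rank $r$ with $A=A_J\Pi$, and let $\Pi^\perp=I-\Pi$. Both sets $\cC$ have two properties.

(a) \emph{If $H,\tilde H\in\cC$, then $H^*=H_J\Pi+\tilde H_{J^c}\Pi^\perp\in\cC$.} Indeed, $H^*H^{*\prime}$ is block diagonal, and its blocks on $J$ and $J^c$ are dominated by the corresponding blocks of $HH'$ and $\tilde H\tilde H'$.

(b) \emph{If $H\in\cC$, then $\|H_J\Pi\|_F^2\le C_0\psi$}, provided $C_0\ge1$. For $i=0$, use that $H_J\Pi$ has rank at most $r$. For $i=1$, let $P$ be the projection onto the column space of $H_J\Pi$. It has rank at most $r$ and is supported on $J\times J$, so
\[
\|H_J\Pi\|_F^2\le\tr\{P(\phi nI+Z)\}\le r\phi n+\sqrt r\,s\,C_0\ell\sqrt n .
\]

Put $G=X'E$, $\lambda_*=C_0\sqrt{\phi(n+s)}$ and $\lambda=C_1\sqrt{\psi/s}$. Consider the event on which
\begin{equation}\label{event}
G\Pi^\perp\in\cC,\qquad\|G_J\|_\op\le\lambda_*,\qquad\text{every row of $G\Pi$ has norm at most }\lambda/2 .
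\end{equation}
For $|I|=s$, we have $\|G_I\|_\op\le\sqrt\phi(\sqrt n+\sqrt s+t)$ with probability at least $1-e^{-t^2/2}$. This controls the second condition and, by a union bound, the first one for $i=0$. For $i=1$, take $Z=G\Pi^\perp G'-(n-r)X'X$. Each entry is a centered sum of $n-r$ independent products of two standard normal variables, so Bernstein's inequality and a union bound apply. Finally, the squared row norms of $G\Pi$ are $\chi^2_r$ variables, and $\psi/s\ge(r+\ell)/2$. Hence (\ref{event}) has probability at least $1/2$ when $C_0$ and $C_1$ are large.

Work on this event and write $M=\hat A-A$. Let $H\in\cC$ attain $\Omega(A)$. By (a), the matrix $H_J\Pi+G_{J^c}\Pi^\perp$ lies in $\cC$. It also attains $\Omega(A)$, so
\[
\Omega(A+M)-\Omega(A)\ge\langle G_{J^c}\Pi^\perp,M\rangle-\sqrt{C_0\psi}\,\|M_J\|_F .
\]
Let the columns of $U$ and $V$ be the singular vectors of $A$ with nonzero singular values. Then $\lambda_*UV'+(I-UU')G_J(I-VV')$ is a subgradient of $\lambda_*\|\cdot\|_*$ at $A$. It is supported on the rows in $J$ and lies within Frobenius distance $3\sqrt r\lambda_*$ of $G_J$. Therefore
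\[
\lambda_*(\|A+M\|_*-\|A\|_*)\ge\langle G_J,M\rangle-3\sqrt r\lambda_*\|M_J\|_F .
\]
The third condition in (\ref{event}) gives
\[
\lambda(\|A+M\|_{2,1}-\|A\|_{2,1})\ge\langle G_{J^c}\Pi,M\rangle+\tfrac\lambda2\|M_{J^c}\|_{2,1}-\lambda\sqrt s\,\|M_J\|_F .
\]
By (\ref{pls}), $\frac12\|XM\|_F^2\le\langle G,M\rangle+\pen(A)-\pen(A+M)$. Insert the last three displays, and choose $C_1$ so large that $\sqrt{C_0\psi}+3\sqrt r\lambda_*\le\lambda\sqrt s$. The noise terms cancel, leaving
\[
\|XM\|_F^2+\lambda\|M_{J^c}\|_{2,1}\le4\lambda\sqrt s\,\|M_J\|_F .
\]
Assumption $\mathfrak A(s,\gamma)$ now yields $\|XM\|_F^2\le16C_1^2\psi/\gamma$.

The fitted value $X\hat A$ is a $1$-Lipschitz function of $Y$, by monotonicity of the subdifferential. We have bounded the median of the $1$-Lipschitz function $\|XM\|_F$ of $E$. Since $\psi/\gamma\ge1$, Gaussian concentration gives the bound on its second moment. \qed

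\subsection{Proof of Theorem \ref{thm:lower}}

We first construct a planted law on $p\times n$ matrices under which each row, taken alone, is exactly standard Gaussian. Let $J$ be a uniform set of $s$ rows. Let $U\in\RR^{p\times r}$ have independent rows $u_i$, uniform on $\{\pm r^{-1/2}\}^r$, for $i\in J$, and zero rows otherwise. For a real number $\beta$, set
\[
\Gamma_{ij}=\beta\langle u_i,u_j\rangle\quad(i\ne j),\qquad\Gamma_{ii}=0 .
\]
Suppose that $I+\Gamma\succeq0$ always. Let $\nu_\beta$ be the law of a matrix whose $n$ columns are independent $N(0,I+\Gamma)$ given $\Gamma$.

\begin{lemma}\label{lem:planted}
If $s^2\le p$ and $2nD^3\beta^2\le r$, then $\Lambda_D(\nu_\beta)^2\le7$.
\end{lemma}

\begin{proof}
Let $H_\alpha$ be the orthonormal Hermite polynomials, and let $\tilde J,\tilde\Gamma$ be an independent copy of $J,\Gamma$. Then
\[
\Lambda_D(\nu_\beta)^2=\EE\sum_{|\alpha|\le D}\EE_\Gamma H_\alpha\cdot\EE_{\tilde\Gamma}H_\alpha .
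\]
The generating function $\EE_\Gamma\exp(\langle y,g\rangle-\|y\|_F^2/2)=\exp\{\tr(y'\Gamma y)/2\}$ shows that $\EE_\Gamma H_\alpha$ vanishes for odd $|\alpha|$ and is homogeneous of degree $j$ in $\Gamma$ for $|\alpha|=2j$. For small $\Gamma$ and $\tilde\Gamma$, a Gaussian integral shows that the two likelihood ratios have inner product $\det(I-\Gamma\tilde\Gamma)^{-n/2}$. By homogeneity, the sum over $|\alpha|=2j$ is therefore always the coefficient of $t^j$ in
\[
\det(I-t\Gamma\tilde\Gamma)^{-n/2}=\exp\Bigl\{\frac n2\sum_{i\ge1}\frac{t^i}{i}\tr(\Gamma\tilde\Gamma)^i\Bigr\}.
\]
Only indices in $I_0=J\cap\tilde J$ contribute to the traces. Thus $|\tr(\Gamma\tilde\Gamma)^i|\le b^i$, where $b$ is the product of the Frobenius norms of the $I_0\times I_0$ blocks of $\Gamma$ and $\tilde\Gamma$. The coefficient of $t^j$ is then at most that of $(1-tb)^{-n/2}$, which is at most $(nb)^j$.

Write $k=|I_0|$. For distinct $i,i'\in J$ we have $\EE\langle u_i,u_{i'}\rangle^{2j}\le(2j/r)^j$. The inequalities of Cauchy--Schwarz and Jensen give
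\[
\EE[b^j\mid J,\tilde J]\le(\beta^2k^2\cdot2j/r)^j .
\]
The variable $k$ is hypergeometric, so $\EE e^k\le\{1+(e-1)s/p\}^s\le6$ and $\EE k^{2j}\le6(2j)^{2j}$. Altogether,
\[
\Lambda_D(\nu_\beta)^2\le1+6\sum_{1\le j\le D/2}\{n\beta^2(2j)^3/r\}^j\le7 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:width}
Let $s^2\le p$. If a compact convex set $K\subset\RR^{p\times n}$ of size at most $R$ contains every element of $\cM(s,r)$ of unit Frobenius norm, then $w(K)^2\gtrsim rn+s\sqrt{rn}/\log^6(2R)$.
\end{lemma}

\begin{proof}
The set $K$ contains the unit ball of the matrices supported on $r$ fixed rows. Hence $0\in K$ and $w(K)^2\gtrsim rn$.

Take $D$ as in (\ref{transfer2}) and $\beta=\{r/(2nD^3)\}^{1/2}\le1$. A draw from $\nu_\beta$ can be written as $\sqrt\beta\,UV'+Z$. Here $V\in\RR^{n\times r}$ is standard Gaussian, and given $(U,V)$ the entries of $Z$ are independent centered normal variables, with variance $1-\beta$ on the rows in $J$ and variance one elsewhere. Since $UV'/\|UV'\|_F\in K$,
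\[
\EE_{\nu_\beta}h\ge\sqrt\beta\,\EE\|UV'\|_F\ge\sqrt{\beta sn/3}.
\]
The last step is H\"older's inequality with $\EE\|UV'\|_F^2=sn$ and $\EE\|UV'\|_F^4\le3(sn)^2$. By (\ref{transfer2}) and Lemma~\ref{lem:planted}, $w(K)^2\gtrsim\beta sn\gtrsim s\sqrt{rn}/D^{3/2}$.
\end{proof}

We now prove the theorem. Work in the Euclidean space $\mathcal H=\{XB:B\in\RR^{p\times n}\}$, and let $G$ be the projection of $E$ onto $\mathcal H$. Let $X_0$ consist of the $s^2$ given columns. Let $\cX$ be the compact set of unit-norm matrices $XA$, where $A\in\cM(s,r)$ is supported on the corresponding rows.

Suppose that a compact convex set $K\subset\mathcal H$ of size at most $R+pn+1$ contains $\cX$. With $X_0^+$ the Moore--Penrose inverse, $\|X_0\|_\op X_0^+K$ satisfies the hypotheses of Lemma~\ref{lem:width} with $p=s^2$. By the Sudakov--Fernique inequality, its width is at most $\sqrt\kappa\,w(K)$. Hence
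\begin{equation}\label{wlower}
w(K)^2\gtrsim\kappa^{-1}\{rn+s\sqrt{rn}/\log^6(R+pn)\}.
\end{equation}
It remains to find such sets whose width is controlled by the risk. Relations between risk and width are familiar in convex denoising \citep{OH}. We give direct arguments.

Put $f(\Theta)=\min\{\pen(B):XB=\Theta\}$. Under our standing assumption, $f$ is closed and its epigraph is a linear image of the epigraph of $\pen$. So $f$ has size at most $R$. For $\Theta=XA$, the fit $\hat\Theta=X\hat A$ satisfies
\begin{equation}\label{kkt}
\Theta+G-\hat\Theta\in\partial f(\hat\Theta).
\end{equation}

\emph{A fixed convex penalty.} Let $\rho^2$ be the left side of (\ref{lower}), which we may assume finite. Fix $\Theta_0\in\dom f$, and let $f^*$ be the convex conjugate of $f$. The recession function of $f$ is
\[
f_\infty(z)=\sup_{t>0}\frac{f(\Theta_0+tz)-f(\Theta_0)}t=\sup_{v\in\dom f^*}\langle v,z\rangle .
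\]
Take $\Theta=tx$ with $x\in\cX$, and let $e_t=\hat\Theta-\Theta$. For $v\in\dom f^*$, Fenchel's inequality and (\ref{kkt}) give
\[
\langle v,tx+e_t\rangle-f^*(v)\le f(\hat\Theta)\le f(\Theta_0)+\langle G-e_t,\,tx+e_t-\Theta_0\rangle .
\]
Take expectations, divide by $t$ and let $t\to\infty$. Since $\EE\|e_t\|_F^2\le\rho^2$, we obtain $\langle v,x\rangle\le\rho$. Thus $\cX$ lies in
\[
K_\infty=\{z:\|z\|_F\le1,\ f_\infty(z)\le\rho\}.
\]
Next take $\Theta=0$. By (\ref{kkt}), $G-\hat\Theta\in\dom f^*$, so $\langle G,z\rangle\le\rho+\|\hat\Theta\|_F$ for all $z\in K_\infty$. It follows that $w(K_\infty)\le2\rho$.

As $t\to\infty$, the compact convex sets
\[
K_t=\{z:\|z\|_F\le1,\ f(\Theta_0+tz)\le f(\Theta_0)+t\rho\}
\]
decrease to $K_\infty$, so $w(K_t)\to w(K_\infty)$. Each $K_t$ is a section of the epigraph of $f$ intersected with a ball, and the ball is described by a linear matrix inequality of order at most $pn+1$. Hence (\ref{wlower}) applies to every $K_t$, which proves (\ref{lower}).

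\emph{A norm with the best tuning parameter.} Now $f$ is a norm on $\mathcal H$. Let $x_0$ maximize $f$ on $\cX$, and scale $f$ so that $f(x_0)=1$. The set $K=\{z:\|z\|_F\le1,\ f(z)\le1\}$ satisfies (\ref{wlower}).

Fix $G$, take $\Theta=tx_0$ with $t=1,2,\dots$, and put $a=\liminf_t\inf_\lambda\|\hat\Theta_\lambda-\Theta\|_F$. If $a<\infty$, choose $t\to\infty$ and $\lambda$ along a sequence on which the errors converge to some $e$ with $\|e\|_F=a$. The residual $v=\Theta+G-\hat\Theta_\lambda$ lies in $\lambda\partial f(\hat\Theta_\lambda)$. Therefore $\langle v,z\rangle\le\lambda$ on $K$, and
\[
\lambda=\frac{\langle v,\hat\Theta_\lambda/t\rangle}{f(\hat\Theta_\lambda/t)}\longrightarrow\langle G-e,x_0\rangle .
\]
In the limit, $\langle G-e,z-x_0\rangle\le0$ on $K$, whence $0\le\max_{z\in K}\langle G,z-x_0\rangle\le2a$. By Fatou's lemma and Jensen's inequality, the maximal risk is at least $\EE a^2\ge w(K)^2/4$. \qed

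\subsection{Proof of Theorem \ref{thm:main}}

We may assume that $\bar h>0$. The first step is the standard factorization of slacks \citep{GPT}, with a rescaling in the spirit of \citet{BDP}.

\begin{lemma}\label{lem:factor}
Let $\cX\subset K$ be finite and nonempty. There are positive semidefinite matrices $Q(x)$, $x\in\cX$, and a measurable positive semidefinite function $P$ such that
\begin{equation}\label{slack}
h(g)-\langle\varphi(g),x\rangle=\tr P(g)Q(x),\qquad\tr Q(x)\le R,\qquad\|\tr P\|_8\le2\bar h .
\end{equation}
\end{lemma}

\begin{proof}
Write $K$ as an affine image of $\{Q\succeq0\}\cap\mathcal L$, and let $Q(x)$ be a preimage of $x$. After restricting to the range of a feasible matrix of maximal rank, we may assume that $\mathcal L$ contains a positive definite matrix. Strong duality, with attainment in the dual, then gives for each $g$ a matrix $P(g)\succeq0$ that satisfies the identity in (\ref{slack}). Choose the solution of least Frobenius norm. It is measurable in $g$, being a pointwise limit of the continuous solutions of quadratically penalized problems.

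Compress all matrices to the range of $\sum_xQ(x)$; if this sum is zero, take $P=0$. Let $\bar Q$ maximize the determinant over the convex hull of the $Q(x)$. First-order optimality gives $\tr\bar Q^{-1}Q(x)\le R$ for all $x$. Replace $Q(x)$ by $\bar Q^{-1/2}Q(x)\bar Q^{-1/2}$ and $P$ by $\bar Q^{1/2}P\bar Q^{1/2}$. Then $\tr P(g)$ is a convex combination of the slacks $h(g)-\langle\varphi(g),x\rangle$, which gives the last bound.
\end{proof}

Let $\cX$ be a finite $\zeta$-net of $K$, with $\zeta>0$ chosen below. Applying $T_\delta$ to the identity in (\ref{slack}) gives
\begin{equation}\label{smooth}
\tr\{T_\delta P(g)\,Q(x)\}+e^{-k\delta}\langle\varphi(g),x\rangle=T_\delta h(g),\qquad x\in\cX .
\end{equation}
Let $S$ be the polynomial of Theorem~\ref{thm:positive} for $\eta=\varepsilon/(8R)$. The function $\Delta(g)=\|T_\delta P(g)-S(g)\|_F$ satisfies
\[
\|\Delta\|_4\le a:=\varepsilon\bar h/(4R).
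\]

Let $\mathcal A_g$ be the affine space of symmetric matrices $M$ for which $\tr MQ(x)+e^{-k\delta}\langle\varphi(g),x\rangle$ is the same for all $x\in\cX$. By (\ref{smooth}), it contains $T_\delta P(g)$. Let $\tilde P(g)$ be the orthogonal projection of $S(g)$ onto $\mathcal A_g$, and let $\tilde h(g)$ be the common value at $M=\tilde P(g)$. The equations that define $\mathcal A_g$ have fixed coefficients, and their right sides are linear in $\varphi(g)$. Hence $\tilde P$ and $\tilde h$ are linear functions of $(S(g),\varphi(g))$. They are polynomials in $g$ of degree at most $k\vee\deg S$. By the Pythagorean theorem and (\ref{smooth}),
\[
\|\tilde P-S\|_F\le\Delta,\qquad\|\tilde P-T_\delta P\|_F\le\Delta,\qquad|\tilde h-T_\delta h|\le R\Delta .
\]

For every $g$ in the support of $\mu$ and every $x\in\cX$, we have $\tr S(g)Q(x)\ge0$. Consequently,
\[
e^{-k\delta}\langle\varphi(g),x\rangle=\tilde h(g)-\tr\tilde P(g)Q(x)\le\tilde h(g)+R\|\tilde P(g)-S(g)\|_F .
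\]
Passing from $\cX$ to $K$ costs at most $\zeta\|\varphi(g)\|_F$. So the polynomial
\[
q=\tilde h+\frac R2\Bigl(a+\frac{\|\tilde P-S\|_F^2}{a}\Bigr)+\zeta\bigl(1+\|\varphi\|_F^2\bigr)
\]
satisfies $q\ge e^{-k\delta}h$ everywhere on the support. Its degree is at most $2(k\vee\deg S)$, which is within (\ref{degree}). Finally,
\[
\|q-T_\delta h\|_2\le Ra+\frac R2\Bigl(a+\frac{\|\Delta\|_4^2}a\Bigr)+\zeta\bigl(1+\|\varphi\|_4^2\bigr)\le\frac{\varepsilon\bar h}2+\zeta\bigl(1+\|\varphi\|_4^2\bigr).
\]
Choosing $\zeta$ small enough completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:positive}}

We need two lemmas. The first gives the geometric decay.

\begin{lemma}\label{lem:variance}
Let $B$ be a random positive semidefinite matrix with $\EE\|B^2\|_F^2<\infty$. Then $V=\EE B^2-(\EE B)^2$ satisfies $0\preceq V\preceq\EE B^2$ and
\[
\|V\|_F^2\le\tfrac12\EE\|B^2\|_F^2 .
\]
\end{lemma}

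\begin{proof}
For positive semidefinite $B$ and $B_0$,
\begin{equation}\label{ps}
\tr(B-B_0)^4\le\|B^2-B_0^2\|_F^2 .
\end{equation}
This known variant of the inequality of \citet{PS} has a short proof. With $Z=B-B_0$, we have $2(B^2-B_0^2)=Z(B+B_0)+(B+B_0)Z$. In an eigenbasis of $Z$, with eigenvalues $z_i$, the diagonal entries of $B^2-B_0^2$ are $z_i(B+B_0)_{ii}$, and $(B+B_0)_{ii}\ge|z_i|$.

Put $\Sigma=\EE B^2$ and $B_0=\Sigma^{1/2}$. Since $V=\EE(B-\EE B)^2$, we have $0\preceq V\preceq\Sigma$, and so $\|V\|_F^2\le\|\Sigma\|_F^2$. Also $\EE(B-B_0)^2=V+(\EE B-B_0)^2\succeq V$. By Jensen's inequality and (\ref{ps}),
\[
\|V\|_F^2\le\EE\tr(B-B_0)^4\le\EE\|B^2-\Sigma\|_F^2=\EE\|B^2\|_F^2-\|\Sigma\|_F^2 .
\]
Add the two bounds on $\|V\|_F^2$.
\end{proof}

The second lemma approximates $T_\tau f$ by a polynomial in $L^8$. We use analytic continuation of the semigroup, a method employed for related estimates by \citet{MN} and \citet{EI}. The input is a theorem of \citet{LP}: for $1<a<\infty$, a symmetric Markov semigroup extends analytically to contractions $T_z$ on complex $L^a$ in the sector $|\arg z|<\arccos|1-2/a|$. For $a=8$, this sector is
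\begin{equation}\label{sector}
|\operatorname{Im}z|<(\sqrt7/3)\operatorname{Re}z .
\end{equation}

\begin{lemma}\label{lem:approx}
Let $0<\tau\le1$, $u=(\tau/11)^3$ and $d\in\mathbb N$. For every symmetric matrix function $F$ with $\|F\|_8<\infty$, there is a symmetric matrix polynomial $\tilde F$ of degree at most $d$ with
\[
\|T_\tau F-\tilde F\|_8\le u^{-1}e^{-ud}\|F\|_8 .
\]
\end{lemma}

\begin{proof}
First let $f=\sum_jf_j$ be a real polynomial. On the closed unit disc, define
\[
\chi(w)=w\exp\{-10(1-w)^{1/3}\},\qquad\Phi(w)=\sum_j\chi(w)^jf_j,
\]
with the principal cube root. The function $\Phi$ is continuous on the closed disc and analytic inside it.

Let $w=e^{i\theta}$ with $0<|\theta|\le\pi$. Then $\Phi(w)=T_zf$ for $z=10(1-w)^{1/3}-i\theta$. Put $b=10|1-w|^{1/3}$. The argument of $(1-w)^{1/3}$ lies in $[-\pi/6,\pi/6]$, and
\[
|\theta|\le\tfrac\pi2|1-w|\le\tfrac\pi2\,2^{2/3}|1-w|^{1/3}\le b/4 .
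\]
Hence $\operatorname{Re}z\ge\sqrt3\,b/2$ and $|\operatorname{Im}z|\le3b/4$. Since $\sqrt3/2<\sqrt7/3$, condition (\ref{sector}) holds. Thus $\|\Phi(w)\|_8\le\|f\|_8$ on the unit circle.

By Cauchy's formula, the Taylor coefficients in $\Phi(w)=\sum_lc_lw^l$ satisfy $\|c_l\|_8\le\|f\|_8$. Because $\chi(0)=0$, each $c_l$ is a real polynomial of degree at most $l$. Choose $w_0\in(0,1)$ with $\chi(w_0)=e^{-\tau}$, that is,
\[
\tau=10(1-w_0)^{1/3}-\log w_0 .
\]
As $\tau\le1$, we have $1-w_0\le10^{-3}$. It follows that $\tau\le11(1-w_0)^{1/3}$, or $1-w_0\ge u$. The polynomial $\mathcal Jf=\sum_{l\le d}c_lw_0^l$ therefore satisfies
\[
\|T_\tau f-\mathcal Jf\|_8\le u^{-1}e^{-ud}\|f\|_8 .
\]
The map $\mathcal J$ is linear and extends by density to $L^8(\mu)$, with values in the polynomials of degree at most $d$.

For a matrix function, let $\tilde F=\mathcal JF$ entrywise. Apply the eighth power of the last inequality to $f=\langle\xi,F\rangle$, and average over a standard Gaussian matrix $\xi$, using $\EE\langle\xi,M\rangle^8=105\|M\|_F^8$.
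\end{proof}

We now prove the theorem. Normalize so that $\|\tr P\|_8=1$. Let $L=\lceil8\log_2(2/\eta)\rceil$ and $\tau=\delta/L$. Starting from $P^{(0)}=P$, define
\[
F^{(j)}=T_\tau\bigl[(P^{(j)})^{1/2}\bigr],\qquad P^{(j+1)}=T_\tau P^{(j)}-(F^{(j)})^2 .
\]
At each point $g$, apply Lemma~\ref{lem:variance} with $B$ equal to $(P^{(j)})^{1/2}$ evaluated at a noisy copy of $g$. This gives
\[
0\preceq P^{(j+1)}\preceq T_\tau P^{(j)},\qquad\|P^{(j+1)}\|_2^2\le\tfrac12\|P^{(j)}\|_2^2 .
\]
In particular the recursion is well defined, $\|\tr P^{(j)}\|_8\le1$ for all $j$, and $\|P^{(L)}\|_2\le2^{-L/2}$. The Frobenius norm of a positive semidefinite matrix is at most its trace, so the Cauchy--Schwarz inequality yields
\[
\|P^{(L)}\|_4^4\le\|P^{(L)}\|_2\,\|P^{(L)}\|_6^3\le2^{-L/2}.
\]
Thus $\|P^{(L)}\|_4\le\eta/2$. Unfolding the recursion,
\begin{equation}\label{unfold}
T_\delta P=\sum_{j=0}^{L-1}T_{(L-1-j)\tau}\bigl[(F^{(j)})^2\bigr]+P^{(L)} .
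\end{equation}

Next, $\|(P^{(j)})^{1/2}\|_8^2=\|\tr P^{(j)}\|_4\le1$, and so $\|F^{(j)}\|_8\le1$. With $u=(\tau/11)^3$, take
\[
d=\bigl\lceil u^{-1}\log\{6L/(u\eta)\}\bigr\rceil\lesssim\delta^{-3}\log^4\{2/(\eta\delta)\}.
\]
Lemma~\ref{lem:approx} provides symmetric matrix polynomials $\tilde F^{(j)}$ of degree at most $d$ with $\|F^{(j)}-\tilde F^{(j)}\|_8\le\eta/(6L)$. By H\"older's inequality,
\[
\bigl\|(F^{(j)})^2-(\tilde F^{(j)})^2\bigr\|_4\le\bigl(\|F^{(j)}\|_8+\|\tilde F^{(j)}\|_8\bigr)\frac\eta{6L}\le\frac\eta{2L}.
\]
Set
\[
S=\sum_{j=0}^{L-1}T_{(L-1-j)\tau}\bigl[(\tilde F^{(j)})^2\bigr].
\]
This is a polynomial of degree at most $2d$. At every point it is a sum of averages of squares of symmetric matrices, so it is positive semidefinite. Since $T_t$ is a contraction for $\|\cdot\|_4$, comparison with (\ref{unfold}) gives $\|T_\delta P-S\|_4\le\eta$. \qed

\subsection{Proof of Corollary \ref{cor:transfer}}

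Let $L_D$ be the polynomial of degree at most $D$ with $\EE_\nu q=\EE_\mu[L_Dq]$ for all $q$ of degree at most $D$. Then $\|L_D\|_2=\Lambda_D(\nu)$ and $\EE_\mu L_D=1$. For the polynomial $q$ of Theorem~\ref{thm:main},
\[
e^{-k\delta}\EE_\nu h\le\EE_\nu q=\EE_\mu h+\EE_\mu[(L_D-1)T_\delta h]+\EE_\mu[L_D(q-T_\delta h)].
\]
The Cauchy--Schwarz inequality and $\sd_\mu(T_\delta h)\le\sd_\mu(h)$ give (\ref{transfer}).

For (\ref{transfer2}), take $\delta=\varepsilon=1$ and let $b$ be the largest Euclidean norm of a point of $K$. Since $0\in K$, we have $h\ge0$ and $w(K)\ge b/\sqrt{2\pi}$. The function $h$ is $b$-Lipschitz, so Gaussian concentration gives $\|h\|_8\lesssim w(K)$. Both $\sd_\mu(h)$ and $\bar h$ are at most $2\|h\|_8$. \qed

\subsection{Proof of Corollary \ref{cor:re}}

The map $\varphi=I-\hat\Sigma$ has pure degree two, $h=1-\gamma_K$, and $\bar h\le1+\|\tr\hat\Sigma\|_8\lesssim p$. The function $\gamma_K^{1/2}$ is $m^{-1/2}$-Lipschitz in $X$, and $\EE\gamma_K\le1$. The Gaussian Poincar\'e inequality therefore gives $\sd_\mu(h)\le2/\sqrt m$.

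Let $\nu$ be the law under which $X'$ has distribution $\nu_\beta$, with $n=m$, $r=1$ and $\beta=-1/(s-1)$. The matrix $I+\Gamma$ is positive semidefinite and annihilates the $s$-sparse vector $U$. Hence $XU=0$ and $h=1$ almost surely under $\nu$.

Apply (\ref{transfer}) with $\delta/3$ in place of $\delta$ and $\varepsilon=c\delta/p$. If $C_\delta$ is large enough, then $2mD^3\le(s-1)^2$, and Lemma~\ref{lem:planted} gives $\Lambda_D(\nu)^2\le7$. For small $c$ we obtain
\[
1-2\delta/3\le1-\EE\gamma_K+2\sqrt{6/m}+\delta/3,
\]
which is the claim. \qed

\subsection{Proof of Corollary \ref{cor:xor}}

For any triples, the sub-Gaussian maximal inequality gives $\EE\max_a\langle g,x(a)\rangle\le\sqrt{2nN}\le\delta N$.

Choose the triples independently and uniformly. The probability that some $t\le n/2$ of them cover at most $3t/2$ indices is at most
\[
\binom Nt\binom n{\lfloor3t/2\rfloor}\Bigl(\frac{3t}{2n}\Bigr)^{3t}\le\bigl(C_\delta'\sqrt{t/n}\bigr)^t,
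\]
where $C_\delta'$ depends only on $\delta$. For a small $c_\delta'>0$, the sum of these bounds over $1\le t\le c_\delta'n$ tends to zero. Fix triples for which none of these events occurs. Every nonempty family of at most $c_\delta'n$ of them then covers some index exactly once.

Let $\nu$ be the law of $x(a)$ for uniform $a$. Every nonconstant Walsh monomial of degree at most $c_\delta'n$ has mean zero under $\nu$, so $\Lambda_D(\nu)=1$ for $D\le c_\delta'n$. With $\varphi(g)=g$, we have $\bar h\le N$, and $h=N$ almost surely under $\nu$. Apply (\ref{transfer}) with both parameters equal to $\delta/2$. If $c_\delta$ is small and $n$ is large, the degree (\ref{degree}) is at most $c_\delta'n$. Thus $e^{-\delta/2}N\le\EE_\mu h+\delta N/2$, and $\EE_\mu h\ge(1-\delta)N$. \qed

\end{document}
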